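# Necessary and sufficient conditions for excision in localizing invariants

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterize the localizing invariants that satisfy Milnor excision. Over a commutative ring $k$, excision for ordinary $k$-algebras is equivalent to being truncating. For invariants preserving filtered colimits it is also equivalent to nil-invariance, which need only be tested on nilpotent algebras that are free of finite rank. We deduce that algebraic $K$-homology with values in a regular ring satisfies excision. We also prove the converse of Tamme's excision theorem for arbitrary ring spectra.

## 1. Introduction

### Conventions

Let $k$ be a connective $E_\infty$-ring, for example the sphere spectrum $\mathbb S$ or a commutative ring. *Algebra* means $E_1$-$k$-algebra, and *ordinary* means discrete. A *localizing invariant* $E$ is a functor from small idempotent complete $k$-linear stable $\infty$-categories to a stable $\infty$-category that sends exact sequences to fibre sequences. Put $E(R)=E(\operatorname{Perf}R)$. For an augmented algebra $R$ put
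$$\tilde E(R)=\operatorname{cofib}(E(k)\to E(R))\simeq\operatorname{fib}(E(R)\to E(k)).$$

The excision problem asks when $E$ sends a pullback square of algebras
$$\begin{array}{ccc}A&\to&A'\\ \downarrow&&\downarrow\\ B&\to&B'\end{array}\tag{$\square$}$$
to a cartesian square. We call $(\square)$ a *Milnor square* if the four algebras are connective and $\pi_0B\to\pi_0B'$ is surjective. For ordinary rings this is the classical notion.

The invariant $E$ is called

* *truncating* if $E(R)\to E(\pi_0R)$ is an equivalence for every connective $R$;
* *finitary* if it preserves filtered colimits;
* *convergent* if it preserves the colimit $C$ of every sequence $C_0\to C_1\to\cdots$ of connective algebras for which the connectivity of $C_i\to C$ tends to infinity.

Finitary invariants and truncating invariants are convergent. So are spectrum-valued invariants, such as $TC$, that send highly connected maps of connective algebras to highly connected maps.

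### Previous results

Suslin [Su], following Suslin–Wodzicki [SW], proved that a non-unital ring satisfies excision in $K$-theory if and only if it is Tor-unital. Tamme [Ta] proved that $E(\square)$ is cartesian for every $E$ if $A\to A'$ is *Tor-unital*, meaning that $A'\otimes_AA'\to A'$ is an equivalence. He asked for conditions on $E$ that make this hypothesis unnecessary.

The best general results I know are due to Land and Tamme [LT19]. They weakened Tamme's hypothesis to $A'\otimes_AB\simeq B'$. They also proved that **truncating invariants satisfy Milnor excision and nil-invariance**. This contains the excision theorems of Cuntz–Quillen, Cortiñas, Geisser–Hesselholt and Dundas–Kittang.

Later work, such as [BKRS, ES, LT23], treats more general squares and categories. Truncation has remained the general criterion on $E$. It was known only to be sufficient, and it is a condition on all connective algebras.

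### New results

**Theorem A.** *Let $k$ be a commutative ring and $E$ a localizing invariant. The following are equivalent.*

1. *$E$ sends Milnor squares of ordinary $k$-algebras to cartesian squares.*
2. *$E$ is truncating.*
3. *$E$ is convergent, and $E(A)\to E(A/I)$ is an equivalence for every nilpotent ideal $I$ in an ordinary $k$-algebra $A$.*
4. *$E$ is convergent, and $\tilde E(k\ltimes N)=0$ for every nilpotent ordinary non-unital algebra $N$ that is free as a $k$-module.*

*If $E$ is finitary, they are also equivalent to:*

5. *$\tilde E(k\ltimes N)=0$ for every nilpotent ordinary non-unital algebra $N$ that is free of finite rank as a $k$-module.*

For example, over a field $k$, a finitary invariant satisfies excision for all algebras if and only if it does not distinguish $k$ from any finite-dimensional local algebra with residue field $k$.

Call an augmented algebra *connected* if its augmentation ideal is $1$-connective.

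**Theorem B.** *Let $k$ be a connective $E_\infty$-ring and $E$ a localizing invariant. The following are equivalent.*

1. *$E$ sends all Milnor squares to cartesian squares.*
2. *$E$ is truncating.*
3. *$E$ is convergent and inverts square-zero extensions of connective algebras by connective bimodules.*
4. *$E$ is convergent, and $\tilde E(R)=0$ for every connected algebra $R$.*

In both theorems, the implications starting from (2) are due to Land and Tamme. The implications ending in (2) are new. They answer Tamme's question by a necessary and sufficient condition, and they reduce excision to nil-invariance.

The finite-rank test gives a new case of excision. Let $\mathcal U_k$ be the universal finitary localizing invariant, with values in the category $\mathrm{Mot}_k$ of localizing motives [BGT, Ef]. *Algebraic $K$-homology* is the mapping spectrum
$$KK_k(R,\Lambda)=\operatorname{map}_{\mathrm{Mot}_k}(\mathcal U_kR,\mathcal U_k\Lambda).$$
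For $k=\Lambda$ regular noetherian, Efimov [Ef, §10] computed it for proper connective algebras, for proper schemes, and for certain smooth schemes.

**Theorem C.** *Let $\Lambda$ be a regular noetherian commutative ring and $k\to\Lambda$ a map of connective $E_\infty$-rings. Then $KK_k(-,\Lambda)$ is truncating and sends every Milnor square to a cartesian square. In particular,*
$$KK_{\mathbb S}(\mathbb Z,\mathbb Z)\simeq K(\mathbb Z),\qquad KK_{\mathbb S}(\mathbb F_p,\mathbb F_p)\simeq K(\mathbb F_p).$$

Finally, Tamme's main theorem becomes an equivalence, with no connectivity assumption.

**Theorem D.** *For a map $f\colon A\to A'$ of $E_1$-ring spectra, the following are equivalent.*

1. *$f$ is Tor-unital.*
2. *Every localizing invariant sends every pullback square $(\square)$ with top row $f$ to a cartesian square.*
3. *Non-connective $K$-theory does so.*

Here (1)⇒(2) is Tamme's theorem and (3)⇒(1) is new. Applied to the augmentation of a unitalization, it gives the analogue of Suslin's equivalence for all non-unital ring spectra.

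## 2. Results used

Write $T(V)$ for the free algebra on a $k$-module $V$, and $T_R(M)$ for the tensor algebra of an $R$-bimodule $M$. Modules are right modules unless stated otherwise. Unadorned tensor products are over $k$.

**(F1) Pullbacks** ([LT19, Main Theorem]; see [LT23, §1] for general $k$). For a pullback square $(\square)$ there is an algebra $A'\odot B$ under $A'$ and $B$, with an algebra map to $B'$ whose underlying map is $A'\otimes_AB\to B'$. For every localizing invariant,
$$E(A)\simeq E(A')\times_{E(A'\odot B)}E(B).$$

**(F2) Pushouts** [LT23, Theorem A]. To a span of algebras $R'\leftarrow R\to S$ is naturally associated an algebra $\widetilde R$ under $R$, with maps to $R'$ and $S$. Its underlying module is $R'\times_{S\otimes_RR'}S$, with the canonical projections. It fits into a commutative square with $R'$, $S$ and the pushout $R'\amalg_RS$, and every localizing invariant sends this square to a cartesian square.

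**(F3) Quotients** (Thomason–Neeman [Ne] and Morita theory [HA, 7.1.2.1]). Let a presentable stable category $\mathcal D$ be generated by a compact object $X$ and a set $\mathcal S$ of compact objects. Let $X\to X'$ be a map with $X'$ right orthogonal to $\mathcal S$ and with cofibre in the localizing subcategory generated by $\mathcal S$. Then the idempotent completion of $\mathcal D^\omega/\operatorname{thick}(\mathcal S)$ is $\operatorname{Perf}$ of the endomorphism algebra of the image of $X$. The underlying module of this algebra is $\hom(X,X')$.

**(F4) Additivity.** For exact $k$-linear functors $F,G$ we have $E(F\oplus G)\simeq E(F)+E(G)$. The inclusion of the diagonal into a triangular matrix algebra is an $E$-equivalence; compare [Ta, Proposition 10].

## 3. Proof of Theorem B

We first express the relative theory of any map through the reduced theory of augmented algebras.

**Proposition 3.1.** *Let $R\to S$ be a map of algebras. There is a sequence $R=C_0\to C_1\to\cdots$ of algebras over $S$, with colimit $S$, with the following properties. Put $J_i=\operatorname{fib}(C_i\to S)$.*

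*(a) There are augmented algebras $H_i$, with augmentation ideal equivalent to $J_i\otimes C_i$ as a $k$-module, and for every localizing invariant there are fibre sequences*
$$\tilde E(H_i)\to E(C_i)\to E(C_{i+1}).$$

*(b) If $R$ is connective and $J_0$ is $1$-connective, then $C_i$ is connective and $J_i$ is $(i+1)$-connective.*

*Proof.* Define $C_{i+1}=C_i\amalg_{T(J_i)}k$, where $T(J_i)\to k$ is the augmentation. The nullhomotopy of $J_i\to S$ defines a map $C_{i+1}\to S$. As a map of modules over $S$, the map $C_i\to C_{i+1}$ factors through $\operatorname{cofib}(J_i\to C_i)\simeq S$. Hence $J_i\to J_{i+1}$ is null, and $\operatorname{colim}C_i\simeq S$.

(a) Let $H_i$ be the algebra that (F2) associates to $C_i\leftarrow T(J_i)\to k$. The fibre of $H_i\to k$ is the fibre of $C_i\to k\otimes_{T(J_i)}C_i$. The cofibre sequence of right modules
$$J_i\otimes T(J_i)\to T(J_i)\to k$$
identifies this fibre with $J_i\otimes C_i$. By (F2), the maps $E(H_i)\to E(k)$ and $E(C_i)\to E(C_{i+1})$ have equivalent fibres.

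(b) Assume the statement for $i$. The word-length filtration on the pushout $C_{i+1}$ starts with $C_i$ and has graded pieces $C_i\otimes(\Sigma J_i\otimes C_i)^{\otimes w}$ for $w\ge0$. So the cofibre of $C_i\to C_{i+1}$ is $(i+2)$-connective. It is also the cofibre of the null map $J_i\to J_{i+1}$, so it has $J_{i+1}$ as a summand. ∎

The next lemma adapts Swan's use of triangular matrices [Sw]. We apply the idea to the unit of an augmented algebra rather than to its augmentation.

**Lemma 3.2.** *Let $R$ be a connected algebra with augmentation ideal $N$. There is a Milnor square*
$$\begin{array}{ccc}k&\to&R\\ \downarrow&&\downarrow\\ \Delta&\to&\Gamma\end{array}$$
*whose bottom map is inverted by every localizing invariant. Moreover, $k\to R$ is a square-zero extension of $R$ by a connective bimodule.*

*Proof.* Regard $X=(N\to R)$ as an object of the category of arrows of $k$-modules. Since $N\to R$ is a map of left $R$-modules, we get an algebra map $R\to\operatorname{End}(X)$.

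The unit splits $R$ as $N\oplus k$. Thus $X=X_1\oplus X_2$, with $X_1=(N\xrightarrow{=}N)$ and $X_2=(0\to k)$. For an arrow $Y=(Y_0\to Y_1)$ we have $\hom(X_1,Y)=\hom_k(N,Y_0)$ and $\hom(X_2,Y)=Y_1$. In particular
$$\hom(X_1,X_2)=0,\qquad \hom(X_2,X_1)=N.$$
Put
$$\Gamma=\tau_{\ge0}\operatorname{End}(X)=\begin{pmatrix}\tau_{\ge0}\operatorname{End}_k(N)&N\\0&k\end{pmatrix},\qquad \Delta=\tau_{\ge0}\operatorname{End}_k(N)\times k.$$
The map $\Delta\to\Gamma$ is an isomorphism on $\pi_0$, and every localizing invariant inverts it by (F4).

As $R$ is connective, its action on $X$ gives an algebra map $R\to\Gamma$. The composite $R\to\Gamma\to\hom(X_2,X)=R$ is the action on $1$, so it is the identity. Hence the composite $R\to\Gamma\to\Gamma/\Delta=N$ is the projection $N\oplus k\to N$. Its fibre is $R\times_\Gamma\Delta$. The algebra map $R\times_\Gamma\Delta\to R\to k$ is therefore an equivalence, which gives the square.

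The corner bimodule $N$ satisfies $N\otimes_\Delta N=0$. So both $\Gamma$ and the trivial square-zero extension $\Delta\oplus N$ are equivalent, under $\Delta$, to $T_\Delta(N)$. Thus $\Delta\to\Gamma$ is the zero section of a trivial square-zero extension. Its pullback along $R\to\Gamma$ is the square-zero extension classified by the corresponding derivation $R\to N$ [HA, §7.4.1]. The kernel is $\Omega N$, which is connective. ∎

*Proof of Theorem B.* (2)⇒(1) is the argument of [LT19]. In a Milnor square, the common fibre $I$ of the rows is connective. So $\pi_0A'$ and $\pi_0B'$ are the quotients of $\pi_0A$ and $\pi_0B$ by the images of $\pi_0I$. Hence $A'\odot B\to B'$ is a $\pi_0$-isomorphism of connective algebras, and (F1) applies.

(1)⇒(2). By Lemma 3.2, $\tilde E$ vanishes on connected algebras. Let $R$ be connective. Then $k\times_{\pi_0R}R$ is connected. Apply (1) to the Milnor square with top row $k\times_{\pi_0R}R\to k$ and bottom row $R\to\pi_0R$. Since $E$ inverts the top row, it inverts the bottom row.

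(1) and (2) imply (3). A truncating invariant is convergent, because $\pi_0C_i$ is eventually constant in the sequences concerned. A square-zero extension of $R$ by a connective bimodule $M$ is the top row of a Milnor square with bottom row $R\to R\oplus\Sigma M$. The bottom row is a $\pi_0$-isomorphism.

(3)⇒(4) follows from the last assertion of Lemma 3.2.

(4)⇒(2). Apply Proposition 3.1 to $R\to\pi_0R$. Each $H_i$ is connected, so each $E(C_i)\to E(C_{i+1})$ is an equivalence. By part (b) and convergence, $E(R)\to E(\pi_0R)$ is an equivalence. ∎

## 4. Connective algebras as quotients of ordinary linear categories

In §§4–5, $k$ is a commutative ring, and we model algebras by homologically graded dg algebras [HA, 7.1.4.6]. The construction below is a variant of the description of the stable category of a Frobenius category as a Verdier quotient, due to Keller–Vossieuw and Rickard. The features we need are its exactness in the algebra and the nilpotence of its finite stages.

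Define complexes $P_i$ of free $k$-modules for $i\ge0$. The complex $P_0$ has one basis element $b_0$, in degree $0$. For $i\ge1$, the complex $P_i$ has basis $t_i,b_i$, in degrees $1-i$ and $-i$, with $dt_i=b_i$. It is contractible. Define chain maps
$$\delta\colon P_i\to P_{i-1},\qquad \delta t_i=b_{i-1},\quad \delta b_i=0.$$
They satisfy $\delta^2=0$.

Let $W$ be a complex concentrated in degrees $\ge0$. Solving the cycle equation gives isomorphisms
$$\theta_j\colon W_j\xrightarrow{\ \cong\ }Z_0(P_j\otimes W),\qquad \theta_j(w)=b_j\otimes w+(-1)^{j+1}t_j\otimes dw,\tag{4.1}$$
where the second term is omitted for $j=0$. They satisfy $\delta\theta_j(w)=(-1)^{j+1}\theta_{j-1}(dw)$. Thus $(Z_0(P_\bullet\otimes W),\delta)$ is the complex $W$, up to the signs of its differentials.

Let $R$ be a dg algebra concentrated in degrees $\ge0$. Define an ordinary $k$-linear category $\mathcal A(R)$. Its objects are $0,1,2,\dots$, and its morphisms $i\to j$ are the maps of dg $R$-modules $P_i\otimes R\to P_j\otimes R$. Applying (4.1) to $W=\operatorname{Hom}_k(P_i,R)$ gives natural isomorphisms
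$$\mathcal A(R)(i,j)\cong\operatorname{Hom}_k(P_i,R)_j\cong\begin{cases}R_j&i=0,\\ R_{j-i}\oplus R_{j-i+1}&i\ge1.\end{cases}\tag{4.2}$$

Let $\mathcal P(R)$ be the full subcategory on the objects $i\ge1$. Let $\mathcal A_m(R)$ and $\mathcal P_m(R)$ be the full subcategories of $\mathcal A(R)$ and $\mathcal P(R)$ on the objects $i\le m$.

**Proposition 4.1.** *(a) The functor $i\mapsto P_i\otimes R$ induces an exact sequence, natural in $R$,*
$$\operatorname{Perf}\mathcal P(R)\to\operatorname{Perf}\mathcal A(R)\to\operatorname{Perf}R.$$

*(b) There are connective algebras $R^{(1)}\to R^{(2)}\to\cdots$ over $R$ and exact sequences*
$$\operatorname{Perf}\mathcal P_m(R)\to\operatorname{Perf}\mathcal A_m(R)\to\operatorname{Perf}R^{(m)}$$
*in which the object $0$ maps to $R^{(m)}$. The map $\pi_jR^{(m)}\to\pi_jR$ is an isomorphism for $j<m$.*

*Proof.* We treat all $1\le m\le\infty$ together, with $m=\infty$ giving (a). Let $h_j=\mathcal A_m(R)(-,j)$, and consider the complex of modules
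$$L=(\cdots\xrightarrow{\delta}h_1\xrightarrow{\delta}h_0),$$
with $h_j$ in degree $j$, stopping at $h_m$ if $m$ is finite. By (4.1), $L(i)$ is, up to signs, the complex $\operatorname{Hom}_k(P_i,R)$ with its terms in degrees $>m$ removed. For $i\ge1$, therefore, $L(i)$ has no homology in degrees $<m$.

If $m=\infty$, put $L'=L$. Otherwise kill the remaining homology at the objects $1,\dots,m$, degree by degree, by attaching sums of $h_1,\dots,h_m$ in degrees $>m$. Call the result $L'$. In either case:

* $L'$ agrees with $L$ in degrees $\le m$;
* $L'(i)$ is acyclic for every object $i\ge1$;
* $L'/h_0$ lies in the localizing subcategory generated by the $h_i$ with $i\ge1$.

By (F3), the quotient of $\operatorname{Perf}\mathcal A_m(R)$ by $\operatorname{Perf}\mathcal P_m(R)$ is $\operatorname{Perf}R^{(m)}$, where $R^{(m)}$ is the endomorphism algebra of the image of $h_0$. Its underlying complex is $L'(0)$, which is connective.

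Let $F$ be the colimit-preserving functor on derived categories that extends $h_i\mapsto P_i\otimes R$. It kills $h_i$ for $i\ge1$. So it induces algebra maps $R^{(m)}\to R$, compatible as $m$ varies. On underlying complexes, this map is
$$L'(0)\to FL'\xleftarrow{\simeq}Fh_0=R.$$
Its restriction to $L(0)$ is $L(0)\to FL\xleftarrow{\simeq}R$, which we now compute.

We have $FL=\operatorname{Tot}(P_\bullet)\otimes R$, where only the $P_j$ with $j\le m$ occur. The direct sum totalization $\operatorname{Tot}(P_\bullet)$ has the $b_j$ in degree $0$ and the $t_j$ in degree $1$, with differential $t_j\mapsto\pm b_j\pm b_{j-1}$. It retracts onto $P_0$ by $t_j\mapsto0$ and $b_j\mapsto\pm b_0$, for suitable signs. This retraction induces a homotopy inverse of $R\to FL$. The resulting chain map $L(0)\to R$ sends $\theta_j(w)$ to $\pm w$, so it is bijective in degrees $\le m$.

Thus $R^{(m)}\to R$ is an isomorphism on $\pi_j$ for $j<m$, and an equivalence if $m=\infty$. Naturality in (a) follows from the definitions of $\mathcal A(R)$ and $F$. ∎

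**Corollary 4.2.** *If $E$ sends ordinary Milnor squares to cartesian squares, then it sends all Milnor squares to cartesian squares.*

*Proof.* Represent $A'\to B'\leftarrow B$ by maps of dg algebras with $B\to B'$ surjective, and pass to the subalgebras $\tau_{\ge0}$. The map $B\to B'$ remains surjective in positive degrees. It is also surjective in degree $0$, since it is surjective on $H_0$ and in degree $1$. So our square is modelled by a strict pullback of dg algebras in degrees $\ge0$ with surjective bottom map.

By (4.2), applying $\mathcal A$ or $\mathcal P$ gives a square of ordinary linear categories, all with the same objects. On each morphism module it is a pullback with surjective bottom map.

For an ordinary linear category $\mathcal C$, let $\mathcal C^+=k\ltimes\bigoplus_{i,j}\mathcal C(i,j)$, and let $e_i\in\mathcal C^+$ be the identity of the object $i$. The projective modules $e_i\mathcal C^+$ span a copy of $\mathcal C$. Their direct sum is the kernel of $\mathcal C^+\to k$, and $k$ is right orthogonal to them. By (F3) we get an exact sequence
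$$\operatorname{Perf}\mathcal C\to\operatorname{Perf}\mathcal C^+\to\operatorname{Perf}k,$$
natural for functors that are the identity on objects.

The squares $\mathcal A(\square)^+$ and $\mathcal P(\square)^+$ are ordinary Milnor squares. Hence $E(\mathcal A(\square))$ and $E(\mathcal P(\square))$ are cartesian. By Proposition 4.1(a), so is $E(\square)$. ∎

## 5. Proof of Theorem A

For a finite set $S$, let $k^S$ be the linear category with object set $S$ whose only morphisms are the scalar multiples of identities and the zero maps.

**Lemma 5.1.** *Let $\mathcal C=k^S\oplus\mathcal N$ be an ordinary linear category with finite object set $S$, where $\mathcal N$ is an ideal. Let $N=\bigoplus_{i,j}\mathcal N(i,j)$, with matrix multiplication. If $\tilde E(k\ltimes N)=0$, then the inclusion $u\colon k^S\to\mathcal C$ is an $E$-equivalence.*

*Proof.* Adjoining finite direct sums to a linear category does not change $\operatorname{Perf}$, so we do this freely. Define $\alpha\colon\mathcal C\to k\ltimes N$ by sending every object to the unique object, identities to $1$, and $n\in\mathcal N(i,j)$ to $n\in N$. Define $\beta\colon k\ltimes N\to\mathcal C$ by sending the unique object to $c=\bigoplus_{i\in S}i$, with $N\subset\operatorname{End}(c)$ acting by matrices.

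We have $\beta\alpha(i)=i\oplus\bigoplus_{l\ne i}l$. With respect to these decompositions, $\beta\alpha(n)=n\oplus0$ for $n\in\mathcal N(i,j)$. Hence
$$\beta\alpha\cong\mathrm{id}\oplus\gamma,$$
where $\gamma(i)=\bigoplus_{l\ne i}l$ and $\gamma(\mathcal N)=0$. The functor $\gamma$ factors through $u$.

Let $q\colon E(\mathcal C)\to Q$ be the cofibre of $E(u)$. Then $qE(\gamma)=0$. The restriction of $\beta$ to $k$ also factors through $u$, and $E(k)\to E(k\ltimes N)$ is an equivalence. So $qE(\beta)=0$. By (F4),
$$q=qE(\beta)E(\alpha)-qE(\gamma)=0.$$
Since $u$ has a retraction, $q$ has a section. Hence $Q=0$. ∎

**Proposition 5.2.** *Assume condition (4) of Theorem A, or assume that $E$ is finitary and satisfies (5). Then $\tilde E(R)=0$ for every connected algebra $R$.*

*Proof.* We have $\pi_0R=k$. Starting from $k$, adjoin free variables to create and kill homology classes in positive degrees. This gives a dg model of $R$ that is free, as a graded algebra, on variables of positive degree. We work with this model. It has $R_0=k$ and $d(R_1)=0$, and every $R_j$ is a free $k$-module.

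The differential of each variable involves finitely many variables of lower degree. So $R$ is a filtered union of dg subalgebras generated by finitely many of the variables. In the finitary case we may therefore assume that there are finitely many variables. Each $R_j$ then has finite rank.

Fix a finite $m\ge1$. The splitting $R=k\oplus R_{\ge1}$ gives
$$\mathcal A_m(R)=\mathcal A_m(k)\oplus\mathcal I,$$
where $\mathcal I$ is the ideal of maps whose matrix entries lie in $R_{\ge1}$.

A composite of $m+1$ morphisms of $\mathcal I$ is a degree-zero element of $\operatorname{Hom}_k(P_i,P_j)\otimes R_{\ge m+1}$. The complexes $P_0,\dots,P_m$ lie in degrees $[-m,0]$, so this tensor product lies in positive degrees. Hence $\mathcal I^{m+1}=0$.

By (4.2), the identities and the maps $\delta$ form a basis of $\mathcal A_m(k)$. Let $\mathcal N$ be the span of $\mathcal I$ and the maps $\delta$. It is an ideal, and
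$$\mathcal A_m(R)=k^{\{0,\dots,m\}}\oplus\mathcal N.$$
Since $\delta^2=0$, we have $\mathcal N^2\subset\mathcal I$, so $\mathcal N$ is nilpotent. By (4.2), its morphism modules are free, and they have finite rank in the finitary case.

Lemma 5.1 now applies to $\mathcal A_m(R)$ and to its full subcategory $\mathcal P_m(R)$. Thus the first two vertical maps in the map of fibre sequences
$$\begin{array}{ccccc}E(k^{\{1,\dots,m\}})&\to&E(k^{\{0,\dots,m\}})&\to&E(k)\\ \downarrow&&\downarrow&&\downarrow\\ E(\mathcal P_m(R))&\to&E(\mathcal A_m(R))&\to&E(R^{(m)})\end{array}$$
are equivalences, and so is the third. By Proposition 4.1(b) and convergence, $E(k)\to E(R)$ is an equivalence. ∎

*Proof of Theorem A.* Corollary 4.2 and Theorem B give (1)⇔(2).

Assume (1) and (2). Then $E$ is convergent. For nil-invariance we may assume $I^2=0$, by induction. The algebra $k\ltimes I$ maps both to $A$ and to $\left(\begin{smallmatrix}k&I\\0&k\end{smallmatrix}\right)$, in each case sending $I$ isomorphically onto an ideal. By (1), the three relative theories for the ideal $I$ agree. The one for the triangular algebra vanishes by (F4). This proves (3).

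The implications (3)⇒(4)⇒(5) are immediate. Finally, assume (4), or assume (5) with $E$ finitary. Proposition 5.2 verifies condition (4) of Theorem B, so $E$ is truncating. ∎

## 6. Proof of Theorem C

We use the following theorem of Efimov [Ef, Theorem 10.10]. Let $\Lambda$ be regular noetherian, and let $A$ be a connective $\Lambda$-algebra that is perfect as a $\Lambda$-module. Then $KK_\Lambda(A,\Lambda)$ is equivalent to $G(\pi_0A)$, the $K$-theory of finitely generated $\pi_0A$-modules. Under this identification, a module corresponds to the functor $\operatorname{Perf}A\to\operatorname{Perf}\Lambda$ that it defines.

First let $k=\Lambda$. The functor $\mathcal C\mapsto\operatorname{map}(\mathcal U_\Lambda\mathcal C,\mathcal U_\Lambda\Lambda)$ is a finitary localizing invariant with values in $\mathrm{Sp}^{\mathrm{op}}$. Let $A=\Lambda\ltimes N$, with $N$ nilpotent and free of finite rank. By Efimov's theorem, restriction along $\Lambda\to A$ is the forgetful map $G(A)\to G(\Lambda)$. This is left inverse to $G(A/N)\to G(A)$, which is an equivalence by Quillen's dévissage theorem. So condition (5) of Theorem A holds, and $KK_\Lambda(-,\Lambda)$ is truncating.

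For general $k$, extension and restriction of scalars along $k\to\Lambda$ preserve exact sequences and filtered colimits of categories. By the universal property of motives, these functors descend to motives together with their unit and counit. Hence
$$KK_k(R,\Lambda)\simeq KK_\Lambda(R\otimes_k\Lambda,\Lambda).$$
For connective $R$, the map $R\otimes_k\Lambda\to\pi_0R\otimes_k\Lambda$ is a $\pi_0$-isomorphism of connective algebras. Thus $KK_k(-,\Lambda)$ is truncating, and it satisfies excision by Theorem B.

If $\Lambda$ is $\mathbb Z$ or $\mathbb F_p$, then $\pi_0(\Lambda\otimes_{\mathbb S}\Lambda)=\Lambda$. Therefore $KK_{\mathbb S}(\Lambda,\Lambda)\simeq KK_\Lambda(\Lambda,\Lambda)\simeq K(\Lambda)$. ∎

This also weakens the properness hypothesis in Efimov's theorem. We have $KK_\Lambda(A,\Lambda)\simeq G(\pi_0A)$ for every connective $\Lambda$-algebra $A$ such that $\pi_0A$ is a finitely generated $\Lambda$-module.

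## 7. Proof of Theorem D

Here $k=\mathbb S$, and only (3)⇒(1) needs proof. We use the stabilization method of Waldhausen and Goodwillie. For a ring spectrum $R$ and a bimodule $M$, put
$$\Phi_R(M)=\operatorname{cofib}\big(K(R)\to K(T_RM)\big).$$

**Step 1. Condition (3) implies that $\Phi_A(M)\to\Phi_{A'}(M)$ is an equivalence for every $A'$-bimodule $M$.**

As in [LT23], apply (F2) to the span of augmentations $R\leftarrow T_R(\Omega M)\to R$, whose pushout is $T_R(M)$. We obtain an algebra $R_M$ under and over $R$, natural in the pair $(R,M)$. Its augmentation ideal is
$$\operatorname{fib}\big(R\to R\otimes_{T_R(\Omega M)}R\big)\simeq\Omega M.$$
The cartesian square in (F2) gives a natural equivalence
$$\operatorname{cofib}(K(R)\to K(R_M))\simeq\Omega\Phi_R(M).$$

The square with top row $A\to A'$ and bottom row $A_M\to A'_M$ is a pullback, since the map of vertical cofibres is the identity of $\Omega M$. Applying (3) to it proves the claim.

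**Step 2. For a left $R$-module $P$ and a right $R$-module $Q$, there is an equivalence $\Phi_R(P\otimes Q)\simeq\Phi_{\mathbb S}(Q\otimes_RP)$, natural in $(R,P,Q)$.**

Let $e_1,e_2$ be the two idempotents of $R\times\mathbb S$. Regard $P=e_1Pe_2$ and $Q=e_2Qe_1$ as bimodules over this product, and put $\Pi=T_{R\times\mathbb S}(P\oplus Q)$. Its corner algebras are
$$e_1\Pi e_1\simeq T_R(P\otimes Q),\qquad e_2\Pi e_2\simeq T(Q\otimes_RP).$$

A $\Pi$-module consists of an $R$-module $X$, a spectrum $Y$, and maps $X\otimes_RP\to Y$ and $Y\otimes Q\to X$. The right orthogonal of $e_1\Pi$ consists of the modules with $X=0$. It is the category of spectra, and the localization of $e_2\Pi$ in it is $\mathbb S$. By (F3) there is an exact sequence
$$\operatorname{Perf}T_R(P\otimes Q)\to\operatorname{Perf}\Pi\to\operatorname{Perf}\mathbb S.$$
It receives a map from the sequence $\operatorname{Perf}R\to\operatorname{Perf}(R\times\mathbb S)\to\operatorname{Perf}\mathbb S$ that is the identity on the last term. This gives the first of the natural equivalences
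$$\Phi_R(P\otimes Q)\xrightarrow{\simeq}\Phi_{R\times\mathbb S}(P\oplus Q)\xleftarrow{\simeq}\Phi_{\mathbb S}(Q\otimes_RP).$$
The same argument with $e_2$ gives the second.

**Step 3. Stabilization.**

Let $\mu\colon A'\otimes_AA'\to A'$ be the multiplication. Take $P=\Sigma^nA'$ and $Q=A'$. Steps 1 and 2 show that $\Phi_{\mathbb S}(\Sigma^n\mu)$ is an equivalence for all $n\ge0$. Hence $\mu$ is inverted by the linearization
$$D(V)=\operatorname{colim}_n\Omega^n\Phi_{\mathbb S}(\Sigma^nV).$$

The functor $\Phi_{\mathbb S}\colon\mathrm{Sp}\to\mathrm{Sp}$ is reduced and preserves filtered colimits. So $D$ is exact [HA, §6.1.1] and preserves filtered colimits. It follows that $D(V)\simeq V\otimes D(\mathbb S)$ for all spectra $V$.

For a connected pointed space $X$, James's theorem gives $T(\Sigma^\infty X)\simeq\Sigma^\infty_+\Omega\Sigma X$. Thus $\Phi_{\mathbb S}(\Sigma^\infty X)$ is the reduced Waldhausen $A$-theory of $\Sigma X$. By Waldhausen's theorem [Wa], the linearization of reduced $A$-theory is $\Sigma^\infty$. Hence $D(\mathbb S)\simeq\Sigma\mathbb S$. So $\Sigma\mu$ is an equivalence, and $f$ is Tor-unital. ∎

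## 8. Remarks on the hypotheses

1. Theorem A does not extend to $k=\mathbb S$. The invariant $L_{T(2)}K$ vanishes on ordinary rings by Mitchell's theorem (see [LMMT]). It does not vanish on $\mathbb S$, since $\mathbb S$ is a retract of $K(\mathbb S)$.

2. In condition (5), algebras with $N^2=0$ do not suffice in general. Efimov [Ef] shows that the universal finitary $\mathbb A^1$-invariant localizing invariant over $\mathbb Q[x]$ is not truncating. It satisfies $\tilde E(k\ltimes N)=0$ whenever $N^2=0$, by the homotopy $n\mapsto tn$. By Theorem A, it fails excision for some Milnor square of ordinary algebras, unlike Weibel's homotopy $K$-theory.

3. The equivalence (1)⇔(2) in Theorems A and B uses no continuity assumption. I do not know whether convergence can be omitted from conditions (3) and (4).
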